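\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\usepackage[capitalize]{cleveref}
\usepackage{indentfirst}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pmone}{\{\pm 1\}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\adeg}{\widetilde{\deg}}
\newcommand{\bias}{\mathsf{bias}}
\newcommand{\calH}{\mathcal{H}}

\title{XOR Lemmas for Karchmer--Wigderson Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove lower bounds on the De Morgan formula size $L$ of the xor of $n$ hard functions. For almost every function $g$ on $k$ bits, and all $2\le n\le 2^{0.99k}$, we show that $L(g^{\oplus n})\ge \Omega(n^{3/2}\cdot L(g)/\log^2 n)$. The trivial bound is $n\cdot L(g)$, and the Karchmer--Raz--Wigderson conjecture predicts $n^2\cdot L(g)$. When the $n$ functions are chosen independently, we prove the predicted bound: $L(g_1\oplus\dots\oplus g_n)\ge\Omega(n^2\cdot 2^k/\log (nk))$, which is optimal up to a constant factor for $n\le \mathrm{poly}(k)$. The second result extends to every outer function, with $n$ replaced by its approximate degree. Both results concern the standard composition of functions, with no relaxation of the associated communication game.
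\end{abstract}

\section{Introduction}

Must a formula that computes the parity of $n$ values of a function $g$ pay both for the parity and for $g$? We give a partial answer for $n$ copies of a random function, and a nearly complete answer for $n$ independent random functions. Background on formulas and communication can be found in the textbook \cite{Jukna}.

Our Boolean functions take values in $\pmone$, with $-1$ standing for true, so xor is multiplication. Given $f:\pmone^n\to\pmone$ and $g:\bits^k\to\pmone$, define
\begin{align*}
(f\diamond g)(x_1,\dotsc,x_n)&=f(g(x_1),\dotsc,g(x_n)),\\
g^{\oplus n}(x_1,\dotsc,x_n)&=g(x_1)\cdot g(x_2)\dotsm g(x_n).
\end{align*}
We call $x_1,\dotsc,x_n$ the \emph{blocks} of the input. Let $L(g)$ and $D(g)$ denote the minimum number of leaves and the minimum depth of a De Morgan formula for $g$. Parity has formula size $\Theta(n^2)$ \cite{Khr}, and a formula for $g^{\oplus n}$ needs $L(g)$ leaves in every block. So
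\begin{align}\label{trivial}
n\cdot L(g)\le L(g^{\oplus n})\le O(n^2)\cdot L(g).
\end{align}

This is a question about deterministic communication. In the \emph{Karchmer--Wigderson game} of $g$, Alice has an input where $g$ is true, Bob has one where $g$ is false, and they must find a coordinate where the inputs differ. The communication complexity of the game is $D(g)$, and the smallest protocol has $L(g)$ leaves \cite{KW}. Iyer and Rao \cite{IR} proved an XOR lemma for the deterministic communication complexity of two-party functions, and named these games as a motivation. Their proof bounds the number of monochromatic rectangles in a cover. It cannot apply here, because the game of any $k$-bit function is covered by $2k$ such rectangles.

Karchmer, Raz and Wigderson \cite{KRW} conjectured that $D(f\diamond g)\approx D(f)+D(g)$, and showed that this would separate $\mathsf{P}$ from $\mathsf{NC}^1$. The version for size is $L(f\diamond g)\approx L(f)\cdot L(g)$ \cite{GMWW}. A recent preprint \cite{Counter} gives particular functions that violate a strong form of the conjecture. However, the application only needs the conjecture for a hard inner function $g$, such as a random one.

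Unfortunately, the known cases of the conjecture have easy inner functions, if we set aside outer functions like AND and OR, where restricting to one block at a time suffices. The conjecture holds when $g$ is parity \cite{Hastad,Tal14,DM}, and when a version of the quantum adversary bound is tight for $g$ \cite{FMT}, which forces $L(g)\le O(k^2)$. Results about hard inner functions change the game. One line of work replaces a function by the universal relation \cite{EIRS,GMWW,MS,CKMS}. Another studies the \emph{strong composition}, where the players must find a difference inside a block on which the values of $g$ differ \cite{Meir}. The closest result to ours is due to Chukhin, Kulikov and Mihajlin:

\begin{theorem}[\cite{CKM}]\label{thm:ckm}
Let $n=2^k$. For almost every $g$ on $k$ bits, every protocol for the strong composition of $n$-bit parity with $g$ has $n^{3-o(1)}$ leaves.
\end{theorem}

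Strong composition can only make the game harder, so \Cref{thm:ckm} gives no bound on formulas. The authors point out that the conjecture is open for the standard composition $g^{\oplus n}$. As far as we know, the best lower bound on $L(g^{\oplus n})$ in their setting was $n^{2+o(1)}$, which is essentially \eqref{trivial}. Our main result closes half of the gap between the two exponents in \eqref{trivial}:

\begin{theorem}\label{thm:main}
Fix $\delta>0$. All but a $2^{-\Omega(2^k)}$ fraction of functions $g$ on $k$ bits satisfy, for every $2\le n\le 2^{(1-\delta)k}$,
\begin{align*}
L(g^{\oplus n})&\ge \Omega\Big(\frac{n^{3/2}\cdot L(g)}{\log^2 n}\Big),\\
D(g^{\oplus n})&\ge D(g)+\tfrac32\log n-2\log\log (nk)-O(1).
\end{align*}
\end{theorem}

Since $L(g^{\oplus n})$ is non-decreasing in $n$ and $\delta$ is arbitrary, this gives $L(g^{\oplus n})\ge n^{5/2-o(1)}$ in the setting of \Cref{thm:ckm}.

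\Cref{thm:main} follows from a bound that holds for every function. A \emph{general formula} is one that may use all binary gates, and $B(h)$ denotes the minimum number of leaves in a general formula for $h$. Let $P_r(g)$ be the minimum of $B(\Phi)$ over all functions $\Phi:\bits^k\times\bits^r\to\pmone$ such that
\[
\Pr_x\Big[g(x)\cdot\E_z[\Phi(x,z)]>0\Big]>3/4 .
\]
So $P_r(g)$ is the size needed to approximate $g$ by a formula that tosses $r$ coins and may have arbitrarily small advantage. We have $P_{r+1}(g)\le P_r(g)\le L(g)$.

\begin{theorem}\label{thm:every}
Fix $\eps>0$. For every $g$ and every $n\ge2$,
$L(g^{\oplus n})\ge n^{3/2}\cdot\Big(\frac{\Omega(P_n(g))}{\log n}-n^{1+\eps}\Big)$.
\end{theorem}

We do not know how to reach the exponent $2$ for identical copies of a random function. We do reach it when every block has its own function. Let $\adeg(f)$ be the least degree of a polynomial that is within $1/3$ of $f$ on every input.

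\begin{theorem}\label{thm:independent}
Let $f:\pmone^n\to\pmone$, let $k$ be sufficiently large, and let $g_1,\dotsc,g_n$ be independent uniformly random functions on $k$ bits. Except with probability $n\cdot2^{-\Omega(2^k)}$,
\[
L\big(f(g_1(x_1),\dotsc,g_n(x_n))\big)\ge\Omega\Big(\frac{\adeg(f)^2\cdot 2^k}{\log(nk)}\Big).
\]
\end{theorem}

Parity has approximate degree $n$, and every function on $k$ bits has formula size $O(2^k/\log k)$ \cite{Lupanov}. So for $n\le\mathrm{poly}(k)$, the xor of $n$ independent random functions has formula size $\Theta(n^2\cdot 2^k/\log k)$. For every $n\le 2^k$, its depth is $k+2\log n-O(\log\log(nk))$.

\Cref{thm:independent} also yields cases of the conjecture with a single inner function whose complexity is far above quadratic. Recall that Andreev's function $A_k$ \cite{Andreev} receives a table of $2^k$ bits and $k$ groups of $\lceil 2^k/k\rceil$ bits. It outputs the entry of the table that is addressed by the $k$ parities of the groups. Its formula size is nearly cubic in its input length \cite{Hastad}.

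\begin{corollary}\label{cor:single}
Let $f:\pmone^n\to\pmone$, with $n\le 2^k$ and $k$ sufficiently large. Then
\[
L(f\diamond g)\ge\Omega\Big(\frac{\adeg(f)^2\cdot L(g)}{\log^3(nk)}\Big)
\]
holds for $g=A_k$. It also holds for some $g$ on $k\lceil\sqrt n\rceil+\lceil\log n\rceil$ bits with $L(g)\ge\Omega(2^k/\log k)$.
\end{corollary}

In particular, the conjecture holds for these inner functions, up to the factor $\log^3(nk)$, whenever $L(f)=O(\adeg(f)^2)$. This includes parity. None of our results improves the cubic lower bound for explicit functions.

Our proofs start with a method of Tal \cite{Tal17}, also used in \cite{KKLMO}. We cut a formula into about $d^2$ pieces, and approximate the top of the formula by a polynomial of degree about $d$. Some monomial then has correlation about $2^{-d}$ with the function. This monomial involves only $d$ pieces, so it is $d$ times smaller than the formula. For independent functions, a counting argument shows that so small a formula cannot achieve this correlation.

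For identical copies, counting fails: the monomial is still large enough to contain many copies of the truth table of $g$. Its restriction to one block is short, but restricting to one block destroys a correlation as small as $2^{-d}$. Our solution is to keep one block free, and to leave each of about $d$ other blocks with a choice between just two random values. The next theorem, which is the main new ingredient, shows that restrictions of this kind are enough to force exponentially small correlation.

Let $H:(\bits^k)^r\to\pmone$. Let $a=(a_j^0,a_j^1)_{j\in[r]}$ consist of $2r$ independent uniform strings in $\bits^k$. For $z\in\bits^r$, write $a^z=(a_1^{z_1},\dotsc,a_r^{z_r})$, and define
\begin{align*}
\bias(H,a)&=\E_z\big[H(a^z)\cdot g^{\oplus r}(a^z)\big],\\
H_{a,i}(x,z)&=H(a_1^{z_1},\dotsc,a_{i-1}^{z_{i-1}},x,a_{i+1}^{z_{i+1}},\dotsc,a_r^{z_r}).
\end{align*}
Say that $i$ is \emph{simple} for $(H,a)$ if $B(H_{a,i})<P_r(g)-r$.

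\begin{theorem}\label{thm:decay}
For every $g$, $H$ and $\gamma>0$,
\[
\Pr_a\Big[|\bias(H,a)|\ge\gamma\text{ and at least $0.99r$ indices are simple for }(H,a)\Big]\le\frac{2^{-r/10}}{\gamma^2}.
\]
\end{theorem}

As in \cite{IR}, the proof goes through the blocks one at a time, though it tracks a second moment in place of entropy. A block with two values behaves like one Boolean variable, so these blocks are subject to shrinkage. If $d$ of the $n$ blocks are kept alive, they retain a $(d/n)^2$ fraction of the leaves, while the free block retains a $1/n$ fraction. These agree at $d=\sqrt n$, and that is the factor we gain over \eqref{trivial}.

\section{Preliminaries and Notation}

Logarithms are base $2$. A \emph{formula}, with no qualifier, is a De Morgan formula: a binary tree of AND and OR gates whose leaves are literals. Constants have size $0$. We have $B(h)\le L(h)$ and $B(h\cdot h')\le B(h)+B(h')$, and neither $B$ nor $L$ increases under restrictions. Every $g$ on $k$ bits has $\log L(g)\le D(g)\le k+2$ \cite{TZ}. We write $\|X\|_q=(\E|X|^q)^{1/q}$.

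Counting trees, gates and literals gives:

\begin{proposition}\label{fact:count}
For every $t\ge0$, at most $2\cdot(128v)^t$ functions $h$ on $v\ge1$ variables have $B(h)\le t$.
\end{proposition}

We need low-degree approximations of formulas. The degree bound below is due to Reichardt \cite{Reichardt}, and the bound on the coefficients is due to Wang \cite{Wang}. Both are stated there with error $1/3$. Composing with a fixed univariate polynomial reduces the error, and changing between the $\bits$ and $\pmone$ conventions only affects $C$.

\begin{lemma}[\cite{Reichardt,Wang}]\label{lem:poly}
There is a constant $C\ge1$ such that every formula with at most $s$ leaves is approximated within $1/10$, on every input, by a multilinear polynomial in its $\pm1$-valued variables that has degree at most $C\sqrt s$, and whose coefficients have absolute values summing to at most $2^{C\sqrt s}$.
\end{lemma}

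A \emph{$p$-random restriction} leaves each variable alive with probability $p$, and otherwise sets it to a uniform bit, independently. The following two facts come from Tal's proof of the shrinkage theorem. Here $\deg$ is the degree as a real multilinear polynomial.

\begin{lemma}[\cite{Tal14}]\label{lem:tal}
There is a constant $C'$ such that every Boolean function $h$ satisfies $L(h)\le2^{C'\deg(h)}$, and for a $p$-random restriction $\rho$ and every $t\ge1$,
$\Pr[\deg(h|_\rho)=t]\le\big(C'p\sqrt{L(h)}\big)^t$.
\end{lemma}

We also use the hypercontractive inequality (see \cite{ODonnell}, Chapter 9).

\begin{lemma}\label{lem:hyper}
If $R(T)=\sum_A c_A\prod_{j\in A}T_j$, where the $T_j$ are independent uniform signs, then $\|R\|_q^2\le\sum_A(q-1)^{|A|}c_A^2$ for every $q\ge2$.
\end{lemma}

The remaining lemmas are variants of standard arguments about cutting formulas \cite{IMZ,Tal14}. We prove them in the form that we need. Suppose $u$ is a node of a formula $\phi$, $v$ is equal to $u$ or below it, and $b\in\{\text{false},\text{true}\}$. Let $\phi_{u,v,b}$ be the subformula rooted at $u$, with the subtree at $v$ replaced by the constant $b$. A \emph{piece} of $\phi$ is either a leaf or a formula $\phi_{u,v,b}$. A formula with $m$ leaves has at most $9m^2$ pieces. A \emph{run} is a set of leaves that are consecutive in the left-to-right order.

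\begin{lemma}\label{lem:mark}
Suppose $w\ge1$ leaves of $\phi$ are marked. Then $\phi$ is equivalent to a read-once formula applied to at most $5w$ pieces of $\phi$. Each of these pieces is either a marked leaf, or has all of its leaves in two runs of unmarked leaves.
\end{lemma}

\begin{proof}
Call a node \emph{active} if its subtree contains a marked leaf. Call it a \emph{terminal} if it is a marked leaf or has two active children. There are $2w-1$ terminals. From each terminal $v$, walk upwards until reaching a node $u$ that is the root or is a child of a terminal. These paths partition the active nodes. The gates are monotone, so the value at $u$ is
\[
\phi_{u,v,\text{false}}\vee\big(\phi_{u,v,\text{true}}\wedge(\text{the value at }v)\big).
\]
Making this replacement on every path gives a read-once formula applied to $w+2(2w-1)$ pieces. The leaves below $u$ that are not below $v$ are unmarked, and they form one run on each side of the subtree at $v$.
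\end{proof}

\begin{lemma}\label{lem:cut}
Let $w$ be a positive integer. Suppose the leaves of $\phi$ have non-negative weights that sum to at most $W$, and that no weight exceeds $W/w$. Then $\phi$ is equivalent to a read-once formula applied to at most $5w$ pieces of $\phi$, each of total weight at most $2W/w$.
\end{lemma}

\begin{proof}
Scan the leaves from left to right. Mark a leaf when the weight seen since the previous mark, including that leaf, exceeds $W/w$. If no leaf gets marked, mark any one leaf. There are at most $w$ marks, and every run of unmarked leaves has weight at most $W/w$. Now apply \Cref{lem:mark}.
\end{proof}

The last lemma is a shrinkage theorem in which some variables are exempt from the restriction.

\begin{lemma}\label{lem:shrink}
For every $q\ge1$ there is a constant $C_q$ with the following property. Suppose $\phi(x,z)$ has at most $\sigma$ leaves, of which at most $w$ read variables of $x$. If $\rho$ is a $p$-random restriction of $z$, then
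\[
\|L(\phi|_\rho)\|_q\le C_q\cdot(w+1+p^2\sigma).
\]
\end{lemma}

\begin{proof}
Let $K$ be a large constant depending on $q$, and set $\sigma_0=1/(Kp^2)$. Mark the leaves that read $x$, every $\lceil\sigma_0\rceil$'th leaf, and the last leaf. There are at most $w+Kp^2\sigma+1$ marks, and every run of unmarked leaves has at most $\sigma_0$ leaves. Apply \Cref{lem:mark}. Every resulting piece $h$ is either a single leaf, or reads only $z$ and has at most $2\sigma_0$ leaves. In the second case, \Cref{lem:tal} gives
\[
\E\big[L(h|_\rho)^q\big]\le\sum_{t\ge1}2^{C'qt}\cdot\big(C'\sqrt{2/K}\big)^t\le1,
\]
when $K$ is large enough. So $\|L(h|_\rho)\|_q\le1$ for every piece. The top formula is read-once, so $L(\phi|_\rho)\le\sum_hL(h|_\rho)$. The triangle inequality then gives $\|L(\phi|_\rho)\|_q\le5(w+Kp^2\sigma+1)$.
\end{proof}

\section{Proof of \Cref{thm:decay}}

We shall prove that for every fixed $J\subseteq[r]$,
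\begin{align}\label{moment}
\E_a\Big[\bias(H,a)^2\cdot\mathbf 1[\text{every $i\in J$ is simple for }(H,a)]\Big]\le(7/8)^{|J|}.
\end{align}
The theorem follows by Markov's inequality and a union bound over the sets $J$ of size $\lceil0.99r\rceil$. Indeed, there are at most $2^{0.09r}$ such sets, and $(7/8)^{0.99r}\le2^{-0.19r}$.

Let $x_1,\dotsc,x_r$ be uniform strings, independent of each other and of $a$. For $0\le t\le r$, define the following function of $(a_{\le t},x_{>t})$:
\[
U_t=\E_{z_{\le t}}\Big[(H\cdot g^{\oplus r})(a_1^{z_1},\dotsc,a_t^{z_t},x_{t+1},\dotsc,x_r)\Big].
\]
Then $U_0^2=1$ and $U_r=\bias(H,a)$. When $a_{<t}$ and $x_{>t}$ are understood, we view any quantity with index $t-1$ as a function of $x_t$ alone. In this notation,
\[
U_t=\frac{U_{t-1}(a_t^0)+U_{t-1}(a_t^1)}2 .
\]

Next we define indicators that record simplicity. For $t\ge1$, let $\chi_t=\chi_t(a_{<t},x_{>t})$ be $1$ if $t\notin J$, or if the function
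\begin{align}\label{restricted}
(x,z_{<t})\mapsto H(a_1^{z_1},\dotsc,a_{t-1}^{z_{t-1}},x,x_{t+1},\dotsc,x_r)
\end{align}
has a general formula with fewer than $P_r(g)-r$ leaves. Otherwise let $\chi_t=0$. Define functions $G_t$ of $(a_{\le t},x_{>t})$ by
\[
G_0=1,\qquad G_t=\chi_t\cdot G_{t-1}(a_t^0)\cdot G_{t-1}(a_t^1).
\]
Unwinding the recursion, $G_r$ is the product of $\chi_t(a_{<t},a_{t+1}^{z_{t+1}},\dotsc,a_r^{z_r})$ over all $t$ and all $z_{>t}$. In each of these factors, the function \eqref{restricted} is a restriction of $H_{a,t}$. So $G_r=1$ whenever every index of $J$ is simple.

Set $Z_t=G_t\cdot U_t$. The left side of \eqref{moment} is at most $\E[Z_r^2]$, and $Z_0^2=1$. It is therefore enough to prove that $\E[Z_t^2]\le\E[Z_{t-1}^2]$ for every $t$, and that $\E[Z_t^2]\le\frac78\cdot\E[Z_{t-1}^2]$ for $t\in J$.

Fix $a_{<t}$ and $x_{>t}$. This determines $\chi_t$. We have
\[
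Z_t^2\le\chi_t\cdot\Big(\frac{Z_{t-1}(a_t^0)+Z_{t-1}(a_t^1)}2\Big)^2,
\]
because the left side vanishes when $G_t=0$, and the two sides are equal when $G_t=1$. The strings $a_t^0,a_t^1$ are independent and uniform, so
\begin{align}\label{step}
\E_{a_t}[Z_t^2]\le\chi_t\cdot\frac{\E_x[Z_{t-1}(x)^2]+\E_x[Z_{t-1}(x)]^2}2 .
\end{align}
The right side is always at most $\E_x[Z_{t-1}(x)^2]$, and it is $0$ when $\chi_t=0$.

It remains to consider the case where $t\in J$ and $\chi_t=1$. We can write
\[
U_{t-1}(x)=g(x)\cdot\E_{z_{<t}}[\Phi(x,z_{<t})],
\]
where $\Phi$ is the function \eqref{restricted} multiplied by $\prod_{j<t}g(a_j^{z_j})\cdot\prod_{j>t}g(x_j)$. Each factor $g(a_j^{z_j})$ is a function of the single bit $z_j$, and the factors $g(x_j)$ are constants. So $B(\Phi)=B(-\Phi)<P_r(g)$. By the definition of $P_r(g)$,
\[
\Pr_x[U_{t-1}(x)>0]\le3/4\qquad\text{and}\qquad\Pr_x[U_{t-1}(x)<0]\le3/4 .
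\]
For each $x$, the value $Z_{t-1}(x)$ is either $U_{t-1}(x)$ or $0$, so the same two bounds hold for $Z_{t-1}$. If $\E_x[Z_{t-1}(x)]\ge0$, then
\begin{align*}
\E_x[Z_{t-1}(x)]^2&\le\E_x\big[Z_{t-1}(x)\cdot\mathbf 1[Z_{t-1}(x)>0]\big]^2\\
&\le\tfrac34\cdot\E_x[Z_{t-1}(x)^2].\tag{by Cauchy--Schwarz}
\end{align*}
The other case is symmetric. So the right side of \eqref{step} is at most $\frac78\cdot\E_x[Z_{t-1}(x)^2]$. Averaging over $a_{<t}$ and $x_{>t}$ completes the proof of \eqref{moment}.

\section{Proof of \Cref{thm:every}}

We may assume that $\eps\le1/2$ and that $g$ is not constant. All constants in this section may depend on $\eps$. Set $S=\max\{L(g^{\oplus n}),n^{5/2+\eps}\}$. We shall prove that
\begin{align}\label{goal}
P_n(g)\le O\Big(\frac{S\log n}{n^{3/2}}\Big).
\end{align}
This implies the theorem, since $L(g^{\oplus n})\ge S-n^{5/2+\eps}$. Because $P_n(g)\le L(g)\le S$, we may assume that $n$ is larger than any fixed constant.

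\paragraph{A small family of monomials.}
Take a formula for $g^{\oplus n}$ with at most $S$ leaves. Apply \Cref{lem:cut} with unit weights, with $W=S$, and with the integer $w_0=\min\{n^2,\lfloor S/n\rfloor\}$. We obtain
\[
g^{\oplus n}=\tau(\phi_1,\dotsc,\phi_m),
\]
where $\tau$ is a read-once formula, $m\le5w_0$, and every $\phi_j$ has at most $\sigma=2S/w_0$ leaves. These parameters satisfy
\begin{align}\label{params}
m\le5n^2,\qquad nm\le5S,\qquad m\sigma\le10S,\qquad\sigma\le2S/n^2+4n .
\end{align}

Let $C$ be the constant of \Cref{lem:poly}, and set
\[
w=\lfloor\eta n/\log^2n\rfloor,\qquad d=\lfloor C\sqrt{5w}\rfloor,
\]
where the constant $0<\eta<1$ is small enough that $6d\log n\le\sqrt n/40$. Each piece of $\tau$ becomes a function of $x_1,\dotsc,x_n$ once we substitute $\phi_1,\dotsc,\phi_m$. Let $\calH$ be the set of products of at most $d$ such functions. Since $\tau$ has at most $225n^4$ pieces,
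\begin{align}\label{pool}
|\calH|\le n^{5d}.
\end{align}
It is important that $\calH$ is fixed before the random choices below are made.

\paragraph{The random restriction.}
Let $p=n^{-1/2}$. Choose independent uniform strings $a_l^0,a_l^1$ for every $l\in[n]$. Put each $l\in[n]$ into a set $I$ independently with probability $p$. For $l\notin I$, choose a uniform bit $z_l$ and fix $x_l=a_l^{z_l}$. For a function $h$ of the $n$ blocks and any $i\in[n]$, let $h^{(i)}$ be obtained by leaving block $i$ free and substituting $a_l^{z_l}$ for every other block $l$. So $h^{(i)}$ is a function of $x_i$ and of the bits $z_l$ with $l\in I\setminus\{i\}$. The random function $h^{(i)}$ is independent of the event $i\in I$.

Let $w_{ij}$ be the number of leaves of $\phi_j$ that read block $i$, and set $\mu_{ij}=w_{ij}+1+\sigma/n$. For any fixed pairs $a$, the substitution $x_l=a_l^{z_l}$ turns each literal of block $l$ into a constant or a literal in $z_l$. So $\phi_j^{(i)}$ is a $p$-random restriction, applied to the bits $z_l$ only, of a formula with at most $\sigma$ leaves, at most $w_{ij}$ of which read $x_i$. By \Cref{lem:shrink} with $q=4/\eps$,
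\begin{align}\label{shrunk}
\|L(\phi_j^{(i)})\|_q\le C_q\cdot\mu_{ij}.
\end{align}
We have $\sum_i\mu_{ij}\le2\sigma+n$ for every $j$, and so $\sum_{i,j}\mu_{ij}\le25S$ by \eqref{params}.

Let $r=|I|$. When $r>0$, give the $j$'th leaf of $\tau$ the weight
\[
\lambda_j=\frac1r\sum_{i\in I}L(\phi_j^{(i)}).
\]
We claim that there is a constant $K$ such that, with probability at least $1/2$,
\begin{align}\label{good}
r\ge\frac{\sqrt n}2,\qquad\sum_j\lambda_j\le\frac{KS}n,\qquad\max_j\lambda_j\le\frac{KS}{n^2}.
\end{align}
The first condition fails with probability at most $4/\sqrt n$, by Chebyshev's inequality. For the second, \eqref{shrunk} gives
\[
\E\Big[\sum_{i\in I}\sum_jL(\phi_j^{(i)})\Big]=p\cdot\sum_{i,j}\E[L(\phi_j^{(i)})]\le25C_q\cdot pS .
\]
With probability at least $3/4$, the sum is at most four times this bound. Dividing by $r\ge\sqrt n/2$ gives the second condition. For the third, \eqref{shrunk} and Markov's inequality show that $L(\phi_j^{(i)})>C_qn^\eps\mu_{ij}$ with probability at most $n^{-4}$. There are at most $5n^3$ pairs $(i,j)$. So, except with probability $5/n$, whenever $r\ge\sqrt n/2$, every $j$ satisfies
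\begin{align*}
\lambda_j&\le\frac{C_qn^\eps(2\sigma+n)}{r}\\
&\le O\Big(n^{\eps-1/2}\cdot\frac S{n^2}+n^{1/2+\eps}\Big)\tag{by \eqref{params}}\\
&\le O(S/n^2).\tag{since $\eps\le1/2$ and $S\ge n^{5/2+\eps}$}
\end{align*}
The three failure probabilities sum to less than $1/2$, which proves the claim.

The event \eqref{good} depends only on $I$, the fixed blocks $(x_l)_{l\notin I}$, and the pairs in $I$. Fix $I$ and $(x_l)_{l\notin I}$ so that \eqref{good} still has probability at least $1/2$. From now on, $a$ denotes the $r$ pairs in $I$, which remain independent and uniform. We view every $H\in\calH$ as a function of the $r$ blocks in $I$. Then $g^{\oplus n}$ becomes $\pm g^{\oplus r}$, and for $i\in I$, the function $H^{(i)}$ is exactly the function $H_{a,i}$ of \Cref{thm:decay}.

\paragraph{Finding a biased monomial.}
Suppose $a$ satisfies \eqref{good}. Set $W=KS/n$. Since $w\le n$, no weight $\lambda_j$ exceeds $W/w$. By \Cref{lem:cut}, $\tau$ is a read-once formula applied to at most $5w$ of its pieces, each of weight at most $2W/w$. Apply \Cref{lem:poly} to this read-once formula. We get coefficients $\alpha_H$ with $\sum_H|\alpha_H|\le2^{d+1}$ such that, on every input,
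\[
g^{\oplus n}\cdot\sum_H\alpha_H\cdot H\ge9/10 .
\]
Here each $H$ is a product of at most $d$ of these pieces, and so belongs to $\calH$. Averaging over the inputs $a^z$ shows that one of these products has
\[
|\bias(H,a)|\ge2^{-d-2}.
\]
If $h$ is a piece of $\tau$, then $L(h^{(i)})$ is at most the sum of $L(\phi_j^{(i)})$ over the leaves $j$ of $h$. So the average of $L(h^{(i)})$ over $i\in I$ is at most the weight of $h$. It follows that
\[
\frac1r\sum_{i\in I}B(H_{a,i})\le\frac{2dW}w .
\]
By Markov's inequality, at least $0.99r$ indices $i\in I$ have $B(H_{a,i})\le200dW/w$.

Now suppose that $200dW/w<P_r(g)-r$. Then these indices are all simple. So, with probability at least $1/2$ over $a$, some $H\in\calH$ satisfies the event in \Cref{thm:decay} with $\gamma=2^{-d-2}$. The union bound gives
\begin{align*}
\frac12&\le|\calH|\cdot2^{2d+4}\cdot2^{-r/10}\tag{\Cref{thm:decay}}\\
&\le n^{6d}\cdot2^{-\sqrt n/20}\tag{by \eqref{pool} and \eqref{good}}\\
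&\le2^{-\sqrt n/40},\tag{by the choice of $\eta$}
\end{align*}
which is false for large $n$. We conclude that
\[
P_n(g)\le P_r(g)\le r+\frac{200dW}w\le n+O\Big(\frac S{n\sqrt w}\Big)\le O\Big(\frac{S\log n}{n^{3/2}}\Big).
\]
This proves \eqref{goal}.

\section{Proof of \Cref{thm:main}}

Fix $r$ and a function $\Phi:\bits^k\times\bits^r\to\pmone$. For a uniformly random $g$, the events $g(x)\cdot\E_z[\Phi(x,z)]>0$ are independent as $x$ varies, and each has probability at most $1/2$. By Hoeffding's inequality, more than $3/4$ of them hold with probability at most $e^{-2^k/8}$. By \Cref{fact:count}, there is a constant $c>0$ such that at most $2e^{2^k/16}$ functions $\Phi$ have $B(\Phi)\le c\cdot2^k/\log(k+r)$. A union bound over $\Phi$ and $r$ shows that, except with probability $2^{-\Omega(2^k)}$,
\begin{align}\label{random}
P_r(g)\ge\frac{c\cdot2^k}{\log(k+r)}\qquad\text{for all }1\le r\le2^k.
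\end{align}

Apply \Cref{thm:every} with $\eps=\delta$. For $n\le2^{(1-\delta)k}$ we have $n^{1+\delta}\le2^{(1-\delta^2)k}=o(2^k/k^2)$, so the subtracted term is negligible when $k$ is large. Hence
\[
L(g^{\oplus n})\ge\Omega\Big(\frac{n^{3/2}\cdot2^k}{\log n\cdot\log(k+n)}\Big).
\]
The bound on size follows because $L(g)\le O(2^k/\log k)$ \cite{Lupanov} and $\log(k+n)\le O(\log k\cdot\log n)$. The bound on depth follows because $D(g^{\oplus n})\ge\log L(g^{\oplus n})$ and $D(g)\le k+2$. For bounded $k$, both bounds follow from \eqref{trivial} and $D(g^{\oplus n})\ge D(g)$.

\section{Proof of \Cref{thm:independent}}

Here we combine Tal's method with the pattern matrices of Sherstov \cite{Sherstov}. The use of hypercontractivity is along the lines of \cite{BRW}.

Let $\Delta=\adeg(f)$. We may assume that $\Delta\ge1$. By linear programming duality, there is a function $\psi:\pmone^n\to\mathbb R$ with
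\[
\E|\psi|=1,\qquad\E[\psi\cdot f]>1/3,\qquad\hat\psi(A)=0\text{ whenever }|A|<\Delta .
\]
In particular, $|\hat\psi(A)|\le1$ for every $A\subseteq[n]$.

Write the input of $g_i$ as $(y,b)$, where $b$ is the last bit, and let $M=2^{k-3}$. By Hoeffding's inequality, except with probability $n\cdot2^{-\Omega(2^k)}$, for every $i$ there are at least $M$ strings $y$ with $g_i(y,0)\ne g_i(y,1)$. Condition on the sets of such strings, and let $Y_i$ consist of the first $M$ of them for $g_i$. The values $T_{i,y}=g_i(y,0)$, for $y\in Y_i$, are still independent uniform signs.

Choose $x_i=(y_i,b_i)$ independently for each $i$, with $y_i$ uniform in $Y_i$ and $b_i$ a uniform bit. Set
\[
u_i=g_i(x_i)=T_{i,y_i}\cdot(-1)^{b_i}.
\]
For every $T$, the vector $u$ is uniform in $\pmone^n$. For a Boolean function $H$ of the $n$ blocks, define
\[
R_H(T)=\E_x[H(x)\cdot\psi(u)].
\]
Let $C$ be the constant of \Cref{lem:poly}, and set $\beta=2^{-3C}/5$ and $q=\beta^2M/4$. Since $k$ is large, $q\ge2$. We first show that $|R_H|<\beta^\Delta$ for every $H$ with a small general formula.

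Fix $H$, and write $\hat H_y(A)=\E_b\big[H(x)\cdot(-1)^{\sum_{i\in A}b_i}\big]$. Then
\[
R_H(T)=\sum_{|A|\ge\Delta}\ \sum_{y_A}\Big(\hat\psi(A)\cdot M^{-|A|}\cdot\E_{y_{[n]\setminus A}}[\hat H_y(A)]\Big)\cdot\prod_{i\in A}T_{i,y_i}.
\]
Distinct pairs $(A,y_A)$ give distinct monomials in $T$. So
\begin{align*}
\|R_H\|_q^2&\le\sum_{|A|\ge\Delta}(q-1)^{|A|}\cdot M^{-2|A|}\sum_{y_A}\E_{y_{[n]\setminus A}}[\hat H_y(A)]^2\tag{\Cref{lem:hyper}}\\
&\le\sum_{|A|\ge\Delta}(q/M)^{|A|}\cdot\E_y[\hat H_y(A)^2]\tag{by convexity}\\
&\le(\beta/2)^{2\Delta}.\tag{by Parseval's identity}
\end{align*}
By Markov's inequality, $\Pr_T[|R_H|\ge\beta^\Delta]\le2^{-\Delta q}$. Set
\[
t=\frac{\Delta q}{2\log(128nk)}.
\]
By \Cref{fact:count}, at most $2\cdot2^{\Delta q/2}$ functions $H$ have $B(H)\le t$. So, except with probability $2^{-\Omega(2^k)}$,
\begin{align}\label{fooled}
|R_H(T)|<\beta^\Delta\qquad\text{for every $H$ with }B(H)\le t .
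\end{align}

Assume \eqref{fooled}, and suppose that $f(g_1(x_1),\dotsc,g_n(x_n))$ has a formula with $S$ leaves. Fixing each $y_i$ to an element of $Y_i$ yields a formula for $f$, up to negating some inputs. So $\Delta\le C\sqrt S$ by \Cref{lem:poly}. We can therefore apply \Cref{lem:cut} with unit weights, $W=C^2S$ and $w=\Delta^2$. This gives a read-once formula applied to at most $5\Delta^2$ pieces, each with at most $2C^2S/\Delta^2$ leaves.

By \Cref{lem:poly}, $f(u)$ is within $1/10$ of a sum $\sum_H\alpha_H\cdot H(x)$, where $\sum_H|\alpha_H|\le2^{3C\Delta}$ and each $H$ is a product of at most $3C\Delta$ pieces. Multiplying by $\psi(u)$ and averaging, we get
\[
\sum_H\alpha_H\cdot R_H(T)\ge\frac13-\frac1{10}>\frac15 .
\]
So one of these products has $|R_H(T)|\ge2^{-3C\Delta}/5\ge\beta^\Delta$. By \eqref{fooled},
\[
t<B(H)\le3C\Delta\cdot\frac{2C^2S}{\Delta^2}.
\]
Rearranging gives $S\ge\Omega(\Delta t)=\Omega(\Delta^2\cdot2^k/\log(nk))$, as required.

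\section{Proof of \Cref{cor:single}}

We may assume that $f$ is not constant. Fix $g_1,\dotsc,g_n$ that satisfy \Cref{thm:independent}, and such that $g_1$ satisfies \eqref{random}. Let $F=f(g_1(x_1),\dotsc,g_n(x_n))$. Let $F_m$ be obtained from $F$ by replacing each of its $nk$ variables with the parity of a group of $m$ new variables.

Following \cite{Andreev,Hastad}, apply a $p$-random restriction to $F_m$, with $p=\min\{1,\ln(4nk)/m\}$. With probability at least $3/4$, every group keeps a live variable. In that case the restricted function has formula size at least $L(F)$. So \Cref{lem:shrink}, with $q=1$ and $w=0$, gives $\frac34L(F)\le C_1\cdot(1+p^2L(F_m))$. Since $L(F)\ge\Omega(2^k/k)$ is large, we obtain
\begin{align}\label{lifted}
L(F_m)\ge\Omega\Big(\frac{m^2\cdot L(F)}{\log^2(nk)}\Big)\ge\Omega\Big(\frac{\adeg(f)^2\cdot2^km^2}{\log^3(nk)}\Big).
\end{align}
It remains to check, for each of the two inner functions $g$, that $F_m$ is a restriction of $f\diamond g$ and that $L(g)\le O(2^km^2)$.

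For Andreev's function, take $m=\lceil2^k/k\rceil$. Fixing the table in the $i$'th block to the truth table of $g_i$ turns $f\diamond A_k$ into $F_m$. A decision tree that queries the $k$ parities has $2^k-1$ internal nodes, so it yields a formula for $A_k$ of size $O(2^km^2)$.

For the second function, take $m=\lceil\sqrt n\rceil$. The input of $g$ consists of $k$ groups of $m$ bits, together with $\lceil\log n\rceil$ bits that encode an index $i\in[n]$. Unused encodings are read as $i=1$. The output is $g_i$ applied to the $k$ parities. Fixing the index in the $i$'th block to $i$ turns $f\diamond g$ into $F_m$. The same decision tree now has a function of the index at each leaf, and such a function has formula size $O(n)$. So $L(g)\le O(2^k(m^2+n))\le O(2^km^2)$. Finally, $L(g)\ge L(g_1)\ge P_1(g_1)\ge\Omega(2^k/\log k)$. Together with \eqref{lifted}, this proves the corollary.

\end{document}
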